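\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sq}{\mathcal S}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathbb E}
\newcommand{\rr}{\mathfrak r}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\title{Moments and non-vanishing of $\GL(2)$ $L$-functions\\
twisted by characters of every fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

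\begin{abstract}
Let $n\ge3$, let $K$ be a number field containing the $n$-th roots of
unity, and let $\pi$ be a cuspidal automorphic representation of $\GL(2)$
over $K$. We prove the bound $Q^{1+\eps}$ predicted by the Lindel\"of
hypothesis for the second moment of $L(\frac12,\pi\otimes\chi)$ and for the
fourth moment of $L(\frac12,\chi)$, where $\chi$ runs over the $n$-th power
residue characters of height at most $Q$. The large sieve gives only
$Q^{1+1/n+\eps}$. We then find an asymptotic formula for the first moment
of $L(\frac12,\pi\otimes\chi)$. It follows that this value is nonzero for
$\gg Q^{1-\eps}$ characters of exact order $n$, whose components at
finitely many places may be prescribed. All results are unconditional.
The proofs rest on an inequality, valid for arbitrary coefficients,
that shortens the range of characters in a mean square.
\end{abstract}

\section{Introduction}

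The large sieve for characters of order $n\ge3$ is weaker than the
quadratic large sieve, and recent lower bounds show that the loss is real.
In applications to $L$-functions it first appears in degree two, where the
Dirichlet polynomials are as long as the family. We show that the
coefficients of these $L$-functions do not suffer the loss. We use this to
prove that every cusp form on $\GL(2)$ has non-vanishing central twists of
order $n$, over any field containing the $n$-th roots of unity.

Fix $n\ge3$, a number field $K\supset\mu_n$, and an embedding
$\mu_n\subset\mathbb C$. Write $q_a$ for the norm of an ideal $a$. For
$x\in K^\times/K^{\times n}$, let $\chi_x$ be the Hecke character with
$\chi_x(p)=(x/p)_n$ at almost all primes $p$. Each Hecke character with
$\chi^n=1$ arises from exactly one $x$. Define its \emph{height} by
\[
 \hgt(\chi_x)=\prod_p q_p^{e_p},\qquad
 e_p\equiv\ord_px\pmod n,\quad 0\le e_p<n .
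\]
There are $\asymp Q$ characters of height at most $Q$.

Throughout, $\pi$ is a cuspidal automorphic representation of
$\GL_2(\mathbb A_K)$ with unitary central character $\omega$, and $\phi$
is a unitary Hecke character. All $L$-functions are products over finite
places with center $s=\frac12$, and $\lambda(b)$ denotes the Dirichlet
coefficients of $L(s,\pi)$.

\subsection{The main results}

For $n$-th-power-free rows and columns of norms at most $A$ and $B$,
de Faveri \cite[Theorem 1.1]{DF} bounds the large-sieve constant by
\[
 (AB)^\eps\bigl(A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}\bigr).
\]
This is sharp for $n=3,4$ by \cite{DR,DDH}, and for $n=6$ by Xu and Sang
\cite{XS}. It gives $Q^{1+1/n+\eps}$ for the two moments below. Our first
theorem removes the factor $Q^{1/n}$.

\begin{theorem}\label{thm:moments}
For every $\eps>0$ there is $A>0$ such that, for $Q\ge1$ and $t\in\mathbb R$,
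\begin{align}
 \sum_{\chi^n=1,\ \hgt(\chi)\le Q}|L(\tfrac12+it,\pi\otimes\chi)|^2
   &\ll_{n,\pi,\eps}Q^{1+\eps}(1+|t|)^A,\label{eq:second}\\
 \sum_{\chi^n=1,\ \hgt(\chi)\le Q}|L(\tfrac12+it,\phi\chi)|^4
   &\ll_{n,\phi,\eps}Q^{1+\eps}(1+|t|)^A.\label{eq:fourth}
\end{align}
\end{theorem}

Call a finite set $S$ of places \emph{admissible} if the ring $\OO_S$ of
$S$-integers is principal and $S$ contains the archimedean places, the
primes dividing $n\operatorname{disc}K$, the primes where $\pi$ or $\phi$
ramifies, and the primes of norm at most $6^{64}$. Every finite set is
contained in an admissible one. For each $v\in S$ choose any character
$\eta_v$ of $K_v^\times$ with $\eta_v^n=1$. The squarefree family with
these local components is
\[
 \mathscr F=\{\chi_x:\ \chi_{x,v}=\eta_v\ (v\in S),\quad
          \ord_px\equiv0\text{ or }1\bmod n\ (p\notin S)\}.
\]
Let $q(\chi)$ be the norm of the part of the conductor prime to $S$. A
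superscript $S$ omits the Euler factors at $S$. Put
$\kappa=\operatorname{Res}_{s=1}\zeta_K^S(s)$ and
$\widehat W(s)=\int_0^\infty W(y)y^{s-1}dy$.

\begin{theorem}\label{thm:first}
Let $S$ be admissible and $W\in C_c^\infty((0,\infty))$. As $Q\to\infty$,
\[
 \sum_{\chi\in\mathscr F}L(\tfrac12,\pi\otimes\chi)\,W\Bigl(\frac{q(\chi)}Q\Bigr)
 =C_S\prod_{p\in S}L(\tfrac12,\pi_p\otimes\eta_p)\;\widehat W(1)\,Q
   +O\Bigl(\frac{Q\log\log Q}{\sqrt{\log Q}}\Bigr),
\]
where
\[
 C_S=\frac{\kappa}{n^{|S|}\zeta_K^S(2)}\prod_{p\notin S}
  \Bigl(1+\frac{q_p}{q_p+1}\sum_{j\ge1}\frac{\lambda(p^{nj})}{q_p^{nj/2}}\Bigr)\ne0 .
\]
\end{theorem}

\begin{corollary}\label{cor:nonvanishing}
For every $\eps>0$ and all large $Q$, there are $\gg Q^{1-\eps}$
characters $\chi\in\mathscr F$ of exact order $n$ with $q(\chi)\le Q$ and
$L(\frac12,\pi\otimes\chi)\ne0$.
\end{corollary}

Neither self-duality nor the Ramanujan conjecture is assumed. Twisting
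$\pi$ by $|\cdot|^{it}$ gives the same statements at every point of the
critical line. We do not obtain a positive proportion of non-vanishing
twists, and for $n=4$ the implied constant in Theorem \ref{thm:first} is
ineffective.

\subsection{Earlier work and the two parts of the proof}

For quadratic characters, the analogue of Theorem \ref{thm:moments} comes
from Heath-Brown's large sieve \cite{HB}, and Li \cite{Li} has evaluated
the second moment. For sextic characters over $\mathbb Q(\sqrt{-3})$, the
fourth moment bound is the case of \cite[Lemma 18.1]{OAI} that is quoted
as an input in \cite[Theorem 2.2]{XS}. Liu \cite{Liu} extends this sextic
bound to fields containing $\mu_{12}$. For general $n$, the second moment
of $L(\frac12,\chi)$ is treated in \cite{BGL,DIPP,DF}. We know of no
earlier proof of \eqref{eq:fourth} for another order $n\ge3$, or of
\eqref{eq:second} for a general $\pi$ and any $n\ge3$.

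Non-vanishing of quadratic twists on $\GL(2)$ is due in general to
Friedberg and Hoffstein \cite{FH}. Brubaker, Friedberg and Hoffstein
\cite{BFH} computed a first moment of cubic twists over
$\mathbb Q(\sqrt{-3})$ and deduced non-vanishing. For general $n$, Chinta,
Friedberg and Hoffstein \cite{CFH} evaluated a first moment for
$\Rea s>2/3$. At the center, Brubaker, Bucur, Chinta, Frechette and
Hoffstein \cite{BBCFH} obtained infinitely many non-vanishing twists under
the hypothesis that one exists. To our knowledge, the existence of one
such twist for every $\pi$ was open for each $n\ge4$.

The first part of our proof concerns the mean square $\Sq(H;\alpha)$, over
rows of norm at most $H$, of a character sum with coefficients $\alpha$
and length $B$. Poisson summation turns it into another mean square, with
$\alpha$ multiplied by Gauss sums. We enlarge the new row range by a factor
$Z$ and apply Poisson summation again, which removes the Gauss sums. Apart
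from common factors, the result is
\[
 \Sq(H;\alpha)\lesssim(H+ZB)\|\alpha\|_2^2+Z\,\Sq(H/Z;\alpha).
\]
On the shorter range an $L$-function has smaller conductor, so a bound for
its moment improves itself. For the fourth moment we cancel the poles by
subtracting a product of two sums with the same total length. This plan,
including the subtraction, comes from the sextic argument of \cite{OAI};
a centered comparison also drives \cite{XS}. The recursion for the
exponent is the one in \cite{HB}. What we add here is a single inequality
for arbitrary coefficients, Proposition \ref{prop:shorten}, which holds
for every $n$ and $K$ and applies to cusp forms.

The second part deduces that $\lambda$ has power-saving cancellation
against Gauss sums of order $n$. The deduction multiplies rows by $n$-th
powers of primes, as \cite{Li} does with squares and \cite{OAI} with sixth
powers. It lets us average a polynomial slightly longer than the family,
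so the dual polynomial in the approximate functional equation can be
slightly shorter than the family. The dual term carries the square of a
Gauss sum, and we find cancellation in it by splitting a prime off the
conductor. Bilinear treatment of Gauss sums goes back to \cite{HBP}, and
factoring the conductor to control a root number appears in \cite{RY}.

\subsection{Analytic inputs}

\begin{description}
\item[Moment bounds.] We use power reciprocity, functional equations,
Rankin--Selberg theory \cite{JS}, the adjoint lift \cite{GJ}, and the
exponent $7/64$ towards the Ramanujan conjecture at all places \cite{BB}.
\item[First moment.] We also use Selberg's sieve. For $n=4$ we add Weil's
theorem on Jacobi sums \cite{We} and the prime number theorem for Hecke
characters.
\end{description}
No result of \cite{DF,OAI,XS} is assumed.

\paragraph{Organization.}
Section \ref{sec:setup} fixes notation. Section \ref{sec:shorten} proves
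the row-shortening inequality, and Section \ref{sec:moments} deduces
Theorem \ref{thm:moments}. Section \ref{sec:gauss} treats Gauss sums and
twisted moments. Section \ref{sec:first} proves Theorem \ref{thm:first}
and its corollary.

\section{Common framework and analytic inputs}\label{sec:setup}

\subsection{Characters, twists, and Gauss sums}

Fix an admissible $S$. Unless stated otherwise, ideals are integral and
prime to $S$. Put $\mathcal V=\prod_{v\in S}K_v^\times/K_v^{\times n}$ and
$\mathcal U=\OO_S^\times/\OO_S^{\times n}\cong(\mathbb Z/n)^{|S|}$. If an
$S$-unit is trivial in $\mathcal V$, its $n$-th root generates an
unramified abelian extension split at $S$, which is trivial because $\OO_S$
is principal. Thus $\mathcal U\subset\mathcal V$. Being free over
$\mathbb Z/n$, it has a complement $\TT$. For each prime $p$ choose a
generator $\varpi_p$ of $p\OO_S$ whose image $[p]$ in $\mathcal V$ lies in
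$\TT$. Extend $\varpi_a$ and $[a]$ multiplicatively and set
\[
 \chi_a(b)=(\varpi_a/b)_n ,
\]
which is zero if $(a,b)\ne1$. This is a version of the family in
\cite{FHL}. The symbol is completely multiplicative in both variables, and
power reciprocity \cite[Exercise 2]{CF} gives
\begin{equation}\label{eq:recip}
 \chi_a(b)=\rr(a,b)\chi_b(a),
\end{equation}
where $\rr$ is a bicharacter of $[a],[b]$. By class field theory, the
characters $\chi_x$ with $x\in\mathcal U$ are exactly the maps
$b\mapsto\nu([b])$ with $\nu\in\widehat\TT$. In particular $|\TT|=n^{|S|}$.

A \emph{twist} of modulus $l$ is a function $\theta=\nu\chi_l$ with
$\nu\in\widehat\TT$. Let $\theta^*$ be the primitive character inducing it.
Its conductor outside $S$ has norm
\[
 R(\theta)=\prod_{n\nmid\ord_pl}q_p .
\]
Products and conjugates of twists are twists. So are $b\mapsto\chi_b(l)$
and the indicator $\chi_{l^n}$ of coprimality to $l$; the latter has $R=1$.
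Every character of order dividing $n$ and height at most $Q$ equals
$\nu\chi_u^*$ for some $\nu$ and some $u$ with $q_u\le Q$.

For a linear combination $\Phi$ of twists, let $\EE\Phi$ be its mean value
over ideals ordered by norm. Thus
$\EE(\nu\chi_l)=\prod_{p\mid l}(1-q_p^{-1})$ if $\nu=1$ and $l$ is an
$n$-th power, and $\EE(\nu\chi_l)=0$ otherwise.

Let $\psi$ be a Hecke character with $\psi^n=1$ and conductor $f$ outside
$S$. Let $\gamma(\psi)$ be the product of its local root numbers at the
primes dividing $f$, for the standard additive character. Then
$|\gamma(\psi)|=1$, and for coprime $f_1,f_2$,
\begin{equation}\label{eq:root}
 \gamma(\psi_1\psi_2)=\gamma(\psi_1)\gamma(\psi_2)\psi_1(f_2)\psi_2(f_1),
 \qquad
 \gamma(\bar\psi)=\overline{\gamma(\psi)}\prod_{v\in S}\psi_v(-1).
\end{equation}
For squarefree $a$, the number $\gamma(a)=\gamma(\chi_a^*)$ is a
normalized Gauss sum of order $n$. When $ab$ is squarefree,
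\eqref{eq:recip} and \eqref{eq:root} give
\begin{equation}\label{eq:gauss}
 \gamma(ab)=\gamma(a)\gamma(b)\chi_a(b)\chi_b(a),\qquad
 \gamma(\chi_a^*\overline{\chi_b^*})=\pm\rr(a,b)\gamma(a)\overline{\gamma(b)},
\end{equation}
where the sign depends only on $[b]$.

\subsection{Size conventions and Hecke eigenvalues}

Constants may depend on $n,K,S,\pi,\phi$. Each estimate has an ambient
parameter $X\ge2$. Lengths lie in $[X^{-C},X^C]$ and moduli have norm at
most $X^C$, for a fixed $C$. A \emph{profile} of frequency $T\ge1$ is a
smooth function $V$, supported in a fixed compact subinterval of
$(0,\infty)$, with $V^{(j)}\ll_jT^j$. We write $F\prec G$ if, for every
small $\eps>0$,
\[
 |F|\ll_\eps X^{O(\eps)}T^{O_\eps(1)}G .
\]
Here $T$ bounds the frequencies of the profiles present, and $1+|t|$ for
each free real parameter $t$. For $f\ge0$ put
\[
 \langle f\rangle=\sum_{\nu\in\widehat\TT}\int_{\mathbb R}f(\nu,t)(1+|t|)^{-A}\,dt .
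\]
The letter $A$ denotes a constant that may be fixed as large as we please,
so polynomial losses in $t$ are harmless inside the bracket. To
\emph{separate} a smooth function $\Phi$ on $y\asymp1$ is to multiply it
by a cutoff and write $\Phi(y)=\int f(t)y^{it}dt$ there. If all derivatives
of $\Phi$ are $O(\Delta)$, then $f(t)\ll\Delta(1+|t|)^{-A}$.

Put $\lambda^\flat=\mu^2\lambda$ and define $\lambda^\sharp$ by
$\lambda=\lambda^\sharp*\lambda^\flat$. Then $\lambda^\sharp$ is supported
on powerful ideals. Put $\lambda^+=|\lambda^\sharp|*|\lambda^\flat|$, so
that $\lambda^+(p)=|\lambda(p)|$. If $a_1,a_2$ are the Satake parameters at
$p$, then
\[
 \sum_j\lambda^\sharp(p^j)y^j=\{(1-a_1y)(1-a_2y)(1+\lambda(p)y)\}^{-1}.
\]
Let $\varrho$ be completely multiplicative with
$\varrho(p)=6\max(|a_1|,|a_2|)$. The bound $|a_i|\le q_p^{7/64}$ of
\cite{BB} and the choice of $S$ give
\begin{equation}\label{eq:pointwise}
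 |\lambda(b)|,\ |\lambda^\sharp(b)|,\ \lambda^+(b)\le\varrho(b)\le q_b^{1/8}.
\end{equation}
We also have $1\le\varrho(p)\le6+6|\lambda(p)|$. The Rankin--Selberg
$L$-functions of $\pi$ and of its adjoint lift \cite{JS,GJ} therefore give,
for $0<\beta\le1$ and $B\ge2$,
\begin{equation}\label{eq:RS}
 \sum_p\frac{|\lambda(p)|^2}{q_p^{1+\beta}}\le\log\frac1\beta+O(1),\qquad
 \sum_{q_b\le B}\frac{\varrho(b)^4}{q_b}\ll(\log B)^{O(1)} .
\end{equation}

\subsection{Poisson summation}

Fix a smooth, compactly supported $w_0\ge0$ on $[0,\infty)$, equal to one
on $[0,1]$. Let $w$ be $w_0$ or a profile. For $\psi$ and $f$ as above,
\[
 L^S(s,\psi)=\gamma(\psi)q_f^{1/2-s}\Gamma_\psi(s)L^S(1-s,\bar\psi),
\]
where $\Gamma_\psi$ is the product of the local gamma factors at $S$. It
is holomorphic for $\Rea s<1$, and it vanishes at $s=0$ because $K$ has a
complex place. This zero cancels the pole of $\widehat w_0$. Mellin
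inversion gives
\begin{equation}\label{eq:poisson}
 \sum_u\psi(u)w\Bigl(\frac{q_u}H\Bigr)=1_{\psi=1}\,\kappa\widehat w(1)H
  +\frac{\gamma(\psi)H}{\sqrt{q_f}}\sum_k\bar\psi(k)\,
     \widetilde w\Bigl(\frac{q_kH}{q_f}\Bigr),
\end{equation}
where $\widetilde w(y)=\frac1{2\pi i}\int_{(2)}\widehat w(1-z)\Gamma_\psi(1-z)y^{-z}dz$.
This function depends on $\psi$ only through its components at $S$.
Moving the line gives $y^j\widetilde w^{(j)}(y)\ll y^{-\eps}(1+y)^{-A}$,
with a constant polynomial in the frequency of $w$.

\begin{lemma}\label{lem:crude}
Let $\mathscr B$ be a set of $O(B)$ $n$-th-power-free ideals whose
radicals have norm at most $B$. For $H\ge1$,
\[
 \sum_{q_u\le H}\Bigl|\sum_{b\in\mathscr B}y_b\chi_b(u)\Bigr|^2
   \ll_\eps(H+B^{2+\eps})\sum_b|y_b|^2 .
\]
The transposed inequality holds with the same factor.
\end{lemma}

\begin{proof}
Insert $w_0$ and open the square. For $b_1\ne b_2$, the twist
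$\chi_{b_1}\bar\chi_{b_2}$ is induced by a nontrivial character with
$q_f\le B^2$. The dual sum in \eqref{eq:poisson} is $O(\sqrt{q_f})$ for
every $H$. After M\"obius inversion, the sum over $u$ is thus
$O(B^{1+\eps})$. The last claim follows by duality.
\end{proof}

\subsection{$L$-values and Dirichlet polynomials}

Shifting $t$, we may assume that $\phi$ is trivial on the diagonal copy of
$\mathbb R_{>0}$. For a twist $\tau$, let $(\mathcal L(s),c_m,Y)$ be one of
\[
 \bigl(L(s,\pi\otimes\tau^*),\ \lambda^\flat(m)\tau(m),\ X\bigr),\qquad
 \bigl(L(s,\phi\tau^*),\ \phi(m)\tau(m),\ X^{1/2}\bigr).
\]
In the second case assume $\phi\tau^*\ne1$. Then $\mathcal L$ is entire.
Comparing Euler factors and using \eqref{eq:pointwise} and \eqref{eq:RS},
we find
\begin{equation}\label{eq:euler}
 \mathcal L(s)=E(s)\sum_mc_mq_m^{-s}.
\end{equation}
Here $E$ and $1/E$ are Dirichlet series over all integral ideals, and on
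$\Rea s=\frac12+\eps$ the sum of the absolute values of their terms is
$\prec1$. Cauchy's formula on the strip $\frac12\le\Rea z\le2$, with kernel
$e^{(z-s)^2}/(z-s)$, gives
\begin{equation}\label{eq:cauchy}
 |\mathcal L(\tfrac12+\eps+it)|\ll_\eps
   1+\int|\mathcal L(\tfrac12+iy)|e^{-(y-t)^2}dy .
\end{equation}

\begin{lemma}\label{lem:compare}
For every profile $V$ and length $B$,
\begin{equation}\label{eq:poly-by-L}
 B^{-1/2}\sum_mc_mV(q_m/B)\prec1+\int|\mathcal L(\tfrac12+iy)|(1+|y|)^{-A}dy .
\end{equation}
There is a fixed profile $V_0$ such that, if $R(\tau)\le X$, then
\begin{equation}\label{eq:L-by-poly}
 \mathcal L(\tfrac12+it)\prec1+\sum_{1\le B=2^j\le X^\eps Y}B^{-1/2}
   \int\Bigl|\sum_mc_mq_m^{iy}V_0(q_m/B)\Bigr|(1+|y|)^{-A}dy .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Mellin inversion on $\Rea s=\frac12+\eps$, with
\eqref{eq:euler} and \eqref{eq:cauchy}. For the second, the approximate
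functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} bounds
$|\mathcal L(\frac12+it)|$ by two smoothly weighted partial sums of its
Dirichlet series. They may be cut at $X^\eps Y$ with error $\prec1$. Write
the coefficients as the convolution given by \eqref{eq:euler}, and take
the terms of $E$ outside by the triangle inequality. Insert a partition of
unity $\sum_BV_0(q_m/B)^2=1$, keep one factor $V_0$, and separate the
remaining weight.
\end{proof}

\section{A row-shortening inequality}\label{sec:shorten}

A \emph{sequence of length $B$} is a sequence $\alpha=(\alpha_m)$
supported on squarefree ideals with $q_m\asymp B$. Define
\[
 F_\alpha(u)=\sum_m\alpha_m\chi_m(u),\qquad
 \Sq(H;\alpha)=\sum_{q_u\le H}|F_\alpha(u)|^2 .
\]
The rows $u$ need not be squarefree, and $\Sq(H;\alpha)=0$ for $H<1$. For
an ideal $g$, a twist $\tau$ and $t\in\mathbb R$, put
\[
 \alpha^\dagger_m=\overline{\alpha_m\gamma(m)},\qquad
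 \alpha[g,\tau,t]_m=\alpha_{gm}\tau(m)q_m^{it}.
\]
The second sequence has length $B/q_g$ and is supported on $(m,g)=1$. It
vanishes unless $g$ is squarefree with $q_g\ll B$, and sums over $g$ are
restricted accordingly. We have $\alpha^{\dagger\dagger}=\alpha$. By
\eqref{eq:gauss},
\begin{equation}\label{eq:commute}
 \bigl(\alpha^\dagger[g,\tau,t]\bigr)^\dagger
   =\gamma(g)\,\alpha[g,\ \rr(\cdot,g)\chi_{g^2}\bar\tau,\ -t].
\end{equation}

\subsection{One Poisson summation}

For a linear combination $\Phi$ of twists, put
\[
 \Delta_H(\Phi)=\sum_uw(q_u/H)\Phi(u)-\kappa\widehat w(1)H\,\EE\Phi .
\]

\begin{lemma}\label{lem:one}
Let $\theta$ be a twist of modulus $l$, and let $f$ be the conductor of
$\theta^*$ outside $S$. Put $\theta_1=\theta$ and $\theta_2=\bar\theta$.
Let $\alpha_1,\alpha_2$ have lengths $B_1,B_2$ and be supported on ideals
prime to $l$. Then
\[
 \Delta_H(\theta F_{\alpha_1}\overline{F_{\alpha_2}})\prec
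 \sum_{c,d}\sum_{e\mid cl}\mu^2(e)\frac{Hq_c}{q_e\sqrt{B_1B_2}}
   \sqrt{\mathcal G_1\mathcal G_2}+X^{-A}\|\alpha_1\|_2\|\alpha_2\|_2,
\]
where
\[
 \mathcal G_i=\bigl\langle\Sq\bigl(X^\eps H_{c,e};\
     \alpha_i[cd,\nu\theta_i\chi_{d^2ef},t]^\dagger\bigr)\bigr\rangle,
 \qquad H_{c,e}=\frac{q_eq_fB_1B_2}{q_c^2H}.
\]
\end{lemma}

\begin{proof}
Write the two columns as $cm_1$ and $cm_2$ with $(m_1,m_2)=1$. Let $l_0$
be the product of the primes dividing $l$ but not $f$. Then
\[
 \theta\chi_{cm_1}\bar\chi_{cm_2}(u)=\psi(u)\sum_{e\mid(u,cl_0)}\mu(e),
 \qquad \psi=\theta^*\chi_{m_1}^*\overline{\chi_{m_2}^*},
\]
and $\psi$ has conductor $fm_1m_2$ outside $S$. Apply \eqref{eq:poisson} at
the scale $H/q_e$. The polar terms add up to the mean value that is
subtracted in $\Delta_H$. The other terms are
\begin{equation}\label{eq:dualterm}
 \frac{\mu(e)H\,\psi(e)\gamma(\psi)}{q_e\sqrt{q_{fm_1m_2}}}
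   \sum_k\bar\psi(k)\,\widetilde w\Bigl(\frac{q_kH}{q_{efm_1m_2}}\Bigr).
\end{equation}
Fix the classes $[m_1]$ and $[m_2]$. This fixes $\widetilde w$. By
\eqref{eq:root} and \eqref{eq:gauss}, the product
$\psi(e)\gamma(\psi)\bar\psi(k)$ equals
\[
 \gamma(m_1)\theta_1(m_1)\chi_{m_1}(ef)\bar\chi_{m_1}(k)\cdot
 \overline{\gamma(m_2)\theta_2(m_2)\chi_{m_2}(ef)\bar\chi_{m_2}(k)}
\]
times a factor of modulus at most one that is independent of $m_1,m_2$.
This expression makes sense without coprimality. Insert
$\sum_{d\mid(m_1,m_2)}\mu(d)$, write $m_i=dm_i'$, and use
\[
 \gamma(dm_i')=\gamma(d)\gamma(m_i')\rr(m_i',d)\chi_{d^2}(m_i').
\]
Expand the class conditions into characters $\nu$. These also absorb the
reciprocity factors.

With $y=q_c^2q_{m_1m_2}/(B_1B_2)\asymp1$, the smooth factor in
\eqref{eq:dualterm} is
\[
 \frac{Hq_c}{q_e\sqrt{q_fB_1B_2}}\;y^{-1/2}\,
   \widetilde w\Bigl(\frac{q_k}{yH_{c,e}}\Bigr).
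\]
The terms with $q_k>X^\eps H_{c,e}$ are negligible. For each other $k$,
separate the function of $y$. Its transform is $\prec(1+|t|)^{-A}$,
uniformly in $k$ and $t$. The sums over $m_1'$ and $m_2'$ are now
independent. Their absolute values are $|F_\beta(k)|$ with
$\beta=\alpha_i[cd,\nu_i\theta_i\chi_{d^2ef},\pm t]^\dagger$.
Cauchy--Schwarz in $k$ and $t$ completes the proof.
\end{proof}

Take $\theta=1$ and $w=w_0$. Distinct squarefree columns are orthogonal
for $\EE$, so for $\alpha$ of length $B$ we obtain
\begin{equation}\label{eq:one}
 \Sq(H;\alpha)\prec H\|\alpha\|_2^2+\sum_{c,d}\sum_{e\mid c}\frac{Hq_c}{q_eB}
 \Bigl\langle\Sq\Bigl(\frac{X^\eps q_eB^2}{q_c^2H};\
    \alpha[cd,\nu\chi_{d^2e},t]^\dagger\Bigr)\Bigr\rangle .
\end{equation}

\subsection{Two Poisson summations}

\begin{proposition}\label{prop:shorten}
For every sequence $\alpha$ of length $B$ and every $Z\ge1$,
\[
 \Sq(H;\alpha)\prec(H+ZB)\|\alpha\|_2^2+Z\sum_g\sum_{r_1r_2\mid g}q_{r_2}
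 \Bigl\langle\Sq\Bigl(\frac H{Zq_{r_1}q_{r_2}^2};\
    \alpha[g,\nu\chi_{r_1r_2^2},t]\Bigr)\Bigr\rangle .
\]
\end{proposition}

\begin{proof}
On the right of \eqref{eq:one}, enlarge the row range by positivity to
\[
 H'=\frac{X^\eps Zq_eB^2}{q_c^2H}.
\]
Apply \eqref{eq:one} again, at length $B'=B/q_{cd}$ and with new variables
$c',d',e'$. By the divisor bound, the new diagonal terms contribute
\[
 \prec\sum_{c,d}\sum_{e\mid c}\frac{ZB}{q_c}\sum_m|\alpha_{cdm}|^2
 \prec ZB\|\alpha\|_2^2 .
\]
For the other terms put
\[
 g=cdc'd',\qquad r_1=ee',\qquad r_2=dc'/e' .
\]
Then $r_1r_2\mid g$. The product of the two weights and the new row range are
\[
 \frac{Hq_c}{q_eB}\cdot\frac{H'q_{c'}}{q_{e'}B'}=X^\eps Zq_{r_2},\qquad
 \frac{X^\eps q_{e'}B'^2}{q_{c'}^2H'}=\frac H{Zq_{r_1}q_{r_2}^2}.
\]
By \eqref{eq:commute}, the new sequence is $\alpha[g,\nu''\tau,t-t']$ times
a scalar of modulus at most one, where $\nu''\in\widehat\TT$ and
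$\tau=\chi_{d^2e}\chi_{(c'd')^2}\bar\chi_{d'^2e'}$. On ideals prime to $g$
we have $\tau=\chi_{r_1r_2^2}$. Each $g$ arises from $\prec1$ tuples, and
the convolution of the two weights in $t$ and $t'$ is $O((1+|t|)^{-A})$.
\end{proof}

\section{The second and fourth moments}\label{sec:moments}

For $\xi\ge1$, let $\HH_2(\xi)$ be the following statement: for every twist
$\theta$ and every $H\ge1$, with $X=2HR(\theta)$,
\[
 \sum_{q_u\le H}|L(\tfrac12+it,\pi\otimes\theta^*\chi_u^*)|^2\prec X^\xi .
\]
Let $\HH_4(\xi)$ be the same statement for
$|L(\frac12+it,\phi\theta^*\chi_u^*)|^4$. Both depend only on $\theta^*$,
so in proving them we may take the modulus of $\theta$ to be
$n$-th-power-free. The convexity bound gives $\HH_2(2)$ and $\HH_4(2)$. We
shall prove $\HH_2(1)$ and $\HH_4(1)$, which contain Theorem
\ref{thm:moments}. Throughout this section put
\[
 \xi'=2-1/\xi,\qquad Z=X^{1-1/\xi},\qquad\text{so that}\qquad
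 ZX=Z(X/Z)^\xi=X^{\xi'} .
\]

\subsection{Cusp forms}

A \emph{$\pi$-sequence} of length $B$ and conductor $R$ is a sequence
\[
 \alpha_m=\lambda^\flat(m)\theta(m)V(q_m/B),
\]
where $V$ is a profile and $\theta$ is a twist with $R(\theta)\le R$. Then
$\alpha[g,\tau,t]$ is a $\pi$-sequence of length $B/q_g$ and conductor
$R\cdot R(\tau)$, times a scalar of modulus at most $|\lambda(g)|$. Indeed,
its twist is $\theta\tau\chi_{g^n}$. By \eqref{eq:recip} and
\eqref{eq:poly-by-L}, $\HH_2(\xi)$ implies
\begin{equation}\label{eq:piseq}
 \Sq(H;\alpha)\prec B(HR)^\xi
\end{equation}
for every $\pi$-sequence and every $H>0$.

\begin{proof}[Proof of $\HH_2(1)$]
Assume $\HH_2(\xi)$. Let $\alpha$ be a $\pi$-sequence of conductor $R$ and
length $B\le X^{1+\eps}$, where $X=2HR$. By \eqref{eq:piseq}, the bracket in
Proposition \ref{prop:shorten} is
\[
 \prec|\lambda(g)|^2\frac B{q_g}
   \Bigl(\frac H{Zq_{r_1}q_{r_2}^2}\,Rq_{r_1r_2}\Bigr)^\xi
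 \le\frac{|\lambda(g)|^2B}{q_gq_{r_2}}\Bigl(\frac XZ\Bigr)^\xi .
\]
By \eqref{eq:RS}, we have $\|\alpha\|_2^2\prec B$ and
$\sum_g|\lambda(g)|^2/q_g\prec1$. Hence $\Sq(H;\alpha)\prec BX^{\xi'}$, and
\eqref{eq:L-by-poly} gives $\HH_2(\xi')$. Starting from $\xi=2$, we obtain
$\HH_2(1+1/j)$ for every $j\ge1$.
\end{proof}

\subsection{Canceling the poles}

Assume $\HH_4(\xi)$. Let $\theta$ have modulus $l$, let $X=2HR(\theta)$,
and put $N_0=X^{1/3}$. For a profile $V$ define
\[
 T_u(N)=\sum_b\phi(b)\theta(b)\chi_b(u)V(q_b/N).
\]

\begin{lemma}\label{lem:centered}
We have
\begin{align}
 \sum_{q_u\le H}|T_u(N)|^4&\prec N^2X^{\xi'}&&(1\le N\le N_0),\label{eq:short}\\
 \sum_{q_u\le H}|T_u(N)^2-T_u(N_0)T_u(N^2/N_0)|^2&\prec N^2X^{\xi'}
   &&(N_0\le N\le X^{1/2+\eps}).\label{eq:centered}
\end{align}
\end{lemma}

\begin{proof}
Put $\Phi(y_1,y_2)=V(y_1/N)V(y_2/N)$ in the first case. In the second,
subtract $V(y_1/N_0)V(y_2N_0/N^2)$ from this function. Expand the product
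over $b_1,b_2$. Write $b_1b_2=hm$ with $h$ powerful, $m$ squarefree and
$(h,m)=1$, and write $b_i=h_im_i$ accordingly. The expression being squared
becomes $\sum_{h_1,h_2}\phi\theta(h)\chi_h(u)F_\alpha(u)$, where
\[
 \alpha_m=\mu^2(m)\,\phi\theta\chi_{h^n}(m)
   \sum_{m_1m_2=m}\Phi(q_{h_1m_1},q_{h_2m_2})
\]
has length $B=N^2/q_h\prec X$. Since $\sum_{h_1,h_2}q_h^{-1/2}\prec1$,
Minkowski's inequality reduces the lemma to
$\Sq(H;\alpha)\prec BX^{\xi'}$.

Apply Proposition \ref{prop:shorten}. Its first term is acceptable. In the
second we may assume $(g,l)=1$. For a row $u$, the polynomial is a sum over
$g_1g_2=g$, with bounded coefficients, of
\begin{equation}\label{eq:double}
 \sum_{m_1,m_2}\mu^2(m_1m_2)\psi(m_1m_2)q_{m_1m_2}^{it}\,
    \Phi(q_{g_1h_1m_1},q_{g_2h_2m_2}),
\end{equation}
where $\psi=\phi\nu'\theta\chi_{ur_1r_2^2(gh)^n}$ and
$\nu'\in\widehat\TT$. Each term of $\Phi$ gives $m_1,m_2$ lengths
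$Y_1,Y_2$ with the same product $Y=B/q_g$. We use Mellin inversion in both
variables, together with
\[
 \prod_p\bigl(1+\psi(p)q_p^{-s_1}+\psi(p)q_p^{-s_2}\bigr)
  =L(s_1,\psi^*)L(s_2,\psi^*)E(s_1,s_2).
\]
Here $E$ is holomorphic and $\prec1$ for $\Rea s_i\ge\frac12+\eps$. Move
both lines to $\Rea s_i=\frac12+\eps$.

If $\psi^*\ne1$, no pole is crossed. By \eqref{eq:cauchy}, H\"older's
inequality and $\HH_4(\xi)$, these rows contribute
$\prec Y(X/Zq_{r_2})^\xi$ to the bracket.

If $\psi^*=1$, we claim that the square of \eqref{eq:double} is
$\prec YX^{2/3}$. In the first case this is the trivial bound, because
$Y\le N_0^2$. In the second case, the residue at $s_1=s_2=1$ for either
term of $\Phi$ is
\[
 Y^{1+it}\,\widehat V(1+it)^2E(1,1)\bigl(\operatorname{Res}_{s=1}\zeta_K(s)\bigr)^2 .
\]
The two residues cancel. The remaining terms are
$\prec YY_1^{-1/2}+YY_2^{-1/2}+Y^{1/2}$. Each of $Y_1,Y_2,Y$ is at least
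$N_0/q_{gh}$. The square is therefore
$\prec Y^2q_{gh}/N_0=YN^2/N_0\prec YX^{2/3}$, as claimed.

If $\psi^*=1$, then $lur_1r_2^2$ is an $n$-th power. As $r_2$ is squarefree
and prime to $l$, this forces $ur_1r_2^2=l'(r_2k)^n$ for an ideal $k$,
where $l'$ is the least ideal making $ll'$ an $n$-th power. There are
$O(H^{1/n}/q_{r_2})$ such rows. Since $n\ge3$, they contribute
$\prec YX/q_{r_2}$ to the bracket.

Multiply both contributions by $Zq_{r_2}$ and sum over $g,r_1,r_2$. The
total is $\prec B\{Z(X/Z)^\xi+ZX\}\ll BX^{\xi'}$.
\end{proof}

\begin{proof}[Proof of $\HH_4(1)$]
Let $\sum'$ omit the rows for which $lu$ is an $n$-th power. By
\eqref{eq:poly-by-L} and $\HH_4(\xi)$, we have
$\sum'|T_u(N')|^4\prec N'^2X^\xi$ for every $N'$. With \eqref{eq:short} at
$N_0$, Cauchy--Schwarz gives
\[
 {\sum}'\,|T_u(N_0)T_u(N^2/N_0)|^2\prec N^2X^{(\xi+\xi')/2}.
\]
Since $\xi'\le\xi$, Lemma \ref{lem:centered} now gives
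$\sum'|T_u(N)|^4\prec N^2X^{(\xi+\xi')/2}$ for all
$1\le N\le X^{1/2+\eps}$. Apply \eqref{eq:L-by-poly} to these rows. The
omitted rows involve only the finitely many functions $L(s,\phi\nu)$, so
they contribute $\prec H$ to the moment. This proves
$\HH_4((\xi+\xi')/2)$. The iterates of this map decrease from $2$ to its
only fixed point, which is $\xi=1$.
\end{proof}

\section{Gauss sums and twisted moments}\label{sec:gauss}

From now on \eqref{eq:piseq} is available with $\xi=1$.

\subsection{Hecke eigenvalues against Gauss sums}

\begin{proposition}\label{prop:gauss}
For a $\pi$-sequence $\alpha$ of length $B$ and conductor $R$,
\[
 \Sq(H;\alpha^\dagger)\prec B\bigl\{H+H^{1/n}(RB)^{1-1/n}\bigr\}.
\]
In particular, for a fixed profile $V$,
\[
 \sum_m\mu^2(m)\lambda(m)\gamma(m)V(q_m/B)\ll B^{1-1/(2n)+\eps}.
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:one} to $\alpha^\dagger$. By \eqref{eq:commute}, the
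sequences on the right are unimodular multiples of
$\alpha[cd,\nu'\chi_{c^2/e},-t]$, which have conductor $Rq_c$. By
\eqref{eq:piseq}, the term indexed by $c,d,e$ is
\[
 \prec\frac{Hq_c}{q_eB}\cdot\frac{q_eB^2}{q_c^2H}\cdot Rq_c\cdot
   |\lambda(cd)|^2\frac B{q_{cd}}=RB^2\frac{|\lambda(cd)|^2}{q_{cd}} .
\]
Hence
\begin{equation}\label{eq:unamplified}
 \Sq(H;\alpha^\dagger)\prec HB+RB^2 .
\end{equation}
This settles the case $H\ge RB$. For $1\le H<RB$, put
$P=C_0(RB/H)^{1/n}$ with a large constant $C_0$. There are $\gg P/\log P$
primes with $P<q_p\le2P$. For each of them,
\[
 F_{\alpha^\dagger}(u)=F_{\alpha^\dagger}(up^n)+\chi_p(u)F_{\alpha^\dagger[p,1,0]}(u).
\]
By \eqref{eq:commute}, $\alpha^\dagger[p,1,0]$ equals $\beta^\dagger$ times
a scalar of modulus at most $|\lambda(p)|$, where $\beta$ is a
$\pi$-sequence of length $B/q_p$ and conductor $Rq_p$. Square, and sum over
$u$ and $p$. An ideal has $\prec1$ representations as $up^n$, so
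\eqref{eq:unamplified} gives
\[
 P\,\Sq(H;\alpha^\dagger)\prec\Sq\bigl((2P)^nH;\alpha^\dagger\bigr)
   +\sum_p|\lambda(p)|^2\,\frac{HB+RB^2}P\prec RB^2 .
\]
Division by $P$ proves the first claim. The second is the case $H=R=1$.
\end{proof}

\subsection{A twisted second moment}

\begin{proposition}\label{prop:twisted}
Let $Y\ge1$, and let $\alpha_1,\alpha_2$ be $\pi$-sequences of lengths
$B_1,B_2\le HY$. Suppose that their twists, and a further twist $\theta$,
have moduli of norm at most $Y$. Then
\[
 \frac{\Delta_H(\theta F_{\alpha_1}\overline{F_{\alpha_2}})}{\sqrt{B_1B_2}}
   \prec Y^{O(1)}H\Bigl(\frac{B_1B_2}{H^2}\Bigr)^{1/(2n)} ,
\]
where the exponent of $Y$ depends only on $n$.
\end{proposition}

\begin{proof}
Let $l$ be the modulus of $\theta$. We have
$F_\alpha=\sum_{g\mid l}\chi_gF_{\alpha[g,\chi_{l^n},0]}$. Absorb the
factors $\chi_g$ into $\theta$. At a cost of $Y^{O(1)}$, we may thus assume
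that both sequences are supported on ideals prime to $l$.

Apply Lemma \ref{lem:one}. The $\pi$-sequence in $\mathcal G_i$ has length
$B_i/q_{cd}$ and conductor $Y^{O(1)}q_dq_e$. The product of these is
$Y^{O(1)}D_i$, where $D_i=q_eB_i/q_c$. If $\{i,j\}=\{1,2\}$, then
$H_{c,e}\le Y^{O(1)}D_iB_j/H$. As $B_j/H\le Y$, Proposition
\ref{prop:gauss} gives
\[
 \mathcal G_i\prec Y^{O(1)}|\lambda(cd)|^2\frac{B_i}{q_{cd}}\,D_i
   \Bigl(\frac{B_j}H\Bigr)^{1/n}.
\]
The term indexed by $c,d,e$ in Lemma \ref{lem:one} is therefore
\[
 \prec Y^{O(1)}\frac{|\lambda(cd)|^2}{q_{cd}}\,H\sqrt{B_1B_2}
   \Bigl(\frac{B_1B_2}{H^2}\Bigr)^{1/(2n)} .
\]
Sum over $c,d,e$ using \eqref{eq:RS}.
\end{proof}

The indicator of the unit ideal is a $\pi$-sequence of length one. Taking
it for $\alpha_2$ evaluates the mean of a single polynomial, even when that
polynomial is somewhat longer than $H$.

\section{The first moment}\label{sec:first}

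The components $\eta_v$ determine the image of $x$ in
$\mathcal V=\mathcal U\times\TT$. Hence there are $\nu_1\in\widehat\TT$ and
$\sigma\in\TT$ with
\[
 \mathscr F=\{\nu_1\chi_a^*:\ a\text{ squarefree},\ [a]=\sigma\}.
\]
Replace $\pi$ by $\pi\otimes\nu_1$, which does not change $C_S$. We may
take $W$ real. Write $\sum^\flat$ for a sum over these $a$, weighted by
$W(q_a/Q)$. The Euler factors at $S$ are constant on $\mathscr F$, so we
must prove
\begin{equation}\label{eq:goal}
 \sumf_aL^S(\tfrac12,\pi\otimes\chi_a^*)=C_S\widehat W(1)Q
   +O\Bigl(\frac{Q\log\log Q}{\sqrt{\log Q}}\Bigr).
\end{equation}
We take $X=Q$. We first fix a small $\vartheta>0$ in terms of $n$, and then
a much smaller $\delta>0$. Put $M=Q^{1-\vartheta}$.

\subsection{An unbalanced approximate functional equation}

For $a$ in the sum,
\[
 L^S(s,\pi\otimes\chi_a^*)=\omega(a)\gamma(a)^2q_a^{1-2s}\Gamma_\sigma(s)
    L^S(1-s,\widetilde\pi\otimes\overline{\chi_a^*}).
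\]
Here $\Gamma_\sigma$ is the product of the gamma factors at $S$. It has
modulus one at $s=\frac12$, and $1/\Gamma_\sigma$ is holomorphic for
$\Rea s\ge\frac14$ by \cite{BB}. Fix a smooth $U:[0,\infty)\to[0,1]$, equal
to one on $[0,\frac12]$ and zero beyond $1$. Integrate the dual
$L$-function against $M^z\widehat U(z)$ and move the line past $z=0$. This
gives
\begin{equation}\label{eq:afe}
 \begin{split}
 L^S(\tfrac12,\pi\otimes\chi_a^*)={}&
 \sum_b\frac{\lambda(b)\chi_a(b)}{\sqrt{q_b}}U^*\Bigl(\frac{q_bM}{q_a^2}\Bigr)\\
 &+\Gamma_\sigma(\tfrac12)\omega(a)\gamma(a)^2\,
 \overline{\sum_b\frac{\lambda(b)\chi_a(b)}{\sqrt{q_b}}U\Bigl(\frac{q_b}M\Bigr)},
 \end{split}
\end{equation}
where
$\widehat{U^*}(z)=-\widehat U(-z)\Gamma_\sigma(\frac12)/\Gamma_\sigma(\frac12+z)$.
Thus $U^*(y)=1+O(y^{1/4})$ and $y^jU^{*(j)}(y)\ll(1+y)^{-A}$.

We now remove large powerful factors. Put
\[
 \lambda_0(b)=\rr(\sigma,b)\sum_{hm=b,\ q_h\le Q^\delta}\lambda^\sharp(h)\lambda^\flat(m),
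\]
and define, for every ideal $u$,
\[
 \mathcal A(u)=\sum_b\frac{\lambda_0(b)\chi_b(u)}{\sqrt{q_b}}
    U^*\Bigl(\frac{q_bM}{q_u^2}\Bigr),\qquad
 \mathcal B(u)=\sum_b\frac{\lambda_0(b)\chi_b(u)}{\sqrt{q_b}}U\Bigl(\frac{q_b}M\Bigr).
\]

\begin{lemma}\label{lem:truncate}
The left side of \eqref{eq:goal} equals
\[
 \sumf_a\mathcal A(a)+\Gamma_\sigma(\tfrac12)
   \sumf_a\omega(a)\gamma(a)^2\overline{\mathcal B(a)}+O(Q^{1-\delta/200}).
\]
\end{lemma}

\begin{proof}
Insert $\lambda=\lambda^\sharp*\lambda^\flat$ in \eqref{eq:afe}. The terms
with $q_h\le Q^\delta$ give $\mathcal A$ and $\mathcal B$, and those with
$q_h>Q^{1+2\vartheta}$ are negligible. By Mellin inversion and
\eqref{eq:euler}, the rest is
\[
 \prec\int|L(s,\pi\otimes\chi_a^*)G_a(s)|(1+|t|)^{-A}dt,\qquad
 G_a(s)=\sum_{Q^\delta<q_h\le Q^{1+2\vartheta}}\frac{\lambda^\sharp(h)\chi_a(h)}{q_h^s},
\]
where $s=\frac12+\eps+it$. In view of $\HH_2(1)$ and \eqref{eq:cauchy}, it
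suffices to show that the $\ell^2$ norm of $G_a(s)$ over $a$ is
$\prec Q^{1/2-\delta/100}$.

Write $h=r^2h'$, where $r$ is squarefree, $(r,h')=1$, and every prime
dividing $h'$ has exponent at least three. Fix $h'$ and a dyadic range
$q_r\asymp B$. Then $B^2q_{h'}\gg Q^\delta$ and $B\ll Q^{1/2+\vartheta}$.
The ideals $r^2$ are $n$-th-power-free. Lemma \ref{lem:crude},
\eqref{eq:pointwise} and \eqref{eq:RS} bound the norm of this part by
\[
 \prec q_{h'}^{-3/8}\Bigl(\frac{Q+B^2}B\Bigr)^{1/2}
 \ll q_{h'}^{-3/8+1/100}\,Q^{1/2-\delta/100}.
\]
The sum over $h'$ converges, because $3/8-1/100>1/3$.
\end{proof}

\subsection{The main term}

\begin{lemma}\label{lem:main}
We have $\sum^\flat_a\mathcal A(a)=C_S\widehat W(1)Q+O(Q^{1-\delta/200})$,
and $C_S\ne0$.
\end{lemma}

\begin{proof}
We have $\sum_{q_h\le Q^\delta}|\lambda^\sharp(h)|q_h^{-1/2}\prec1$.
Mellin inversion and $\HH_2(1)$ therefore give
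$\sum_{q_u\asymp Q}|\mathcal A(u)|^2\prec Q$. Replace $\mu^2(a)$ by the sum
of $\mu(d)$ over $d^2\mid a$ with $q_d\le Q^\delta$. The difference is
$\prec1$ and is supported on $O(Q^{1-\delta})$ ideals. By Cauchy--Schwarz,
the replacement costs $\prec Q^{1-\delta/2}$.

Write $a=d^2u$ and $H=Q/q_d^2$, and expand the condition $[a]=\sigma$ into
characters. Open the convolution $\lambda_0$, and divide $m$ smoothly into
dyadic ranges $q_m\asymp B$. The ranges with $B>Q^{1+2\vartheta}$ are
negligible. In the others, separate $U^*$ as a function of
$(q_m/B)(q_u/H)^{-2}$. Each resulting sum is covered by Proposition
\ref{prop:twisted}, with $B_1=B$, $B_2=1$ and $Y=Q^{O(\vartheta)}$. The
total error is $\prec Q^{1-1/(2n)+O(\vartheta)}$. We fix $\vartheta$ so that
this is $O(Q^{1-1/(4n)})$.

The mean value over $u$ vanishes unless $b=k^n$. Undoing the separation,
we find that the main terms add up, with negligible error, to
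\[
 \frac\kappa{|\TT|}\int_0^\infty W\Bigl(\frac yQ\Bigr)
 \sum_k\frac{\lambda_0(k^n)}{q_k^{n/2}}U^*\Bigl(\frac{q_k^nM}{y^2}\Bigr)
 \prod_{p\mid k}\Bigl(1-\frac1{q_p}\Bigr)
 \sum_{\substack{q_d\le Q^\delta\\(d,k)=1}}\frac{\mu(d)}{q_d^2}\,dy .
\]
The summand is $O(q_k^{-3n/8})$, and $n(3/8-1/100)>1$. Hence the terms
with $q_k^n>Q^\delta$ contribute $O(Q^{1-\delta/100})$. In the other terms
$\lambda_0(k^n)=\lambda(k^n)$ and $U^*=1+O(Q^{-1/4})$. Completing the sums
over $d$ and $k$ gives $C_S\widehat W(1)Q$. The factor of $C_S$ at $p$
differs from one by at most $2q_p^{-9/8}<1$, so $C_S\ne0$.
\end{proof}

\subsection{The term with the root number}

Put $P_1=(\log Q)^{C_1}$, with $C_1$ a large constant. Let $\mathscr P$ be
the set of primes with $P_1<q_p\le Q^\delta$. For $n\ne4$, let
$c_b=\lambda_0(b)q_b^{-1/2}U(q_b/M)$. For $n=4$, replace $U(q_b/M)$ here by
$U(q_b/M)-U(q_b/P_1)$. Put $\mathcal C(u)=\sum_bc_b\chi_b(u)$.

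\begin{lemma}\label{lem:dual}
We have
\[
 \sumf_a\overline{\omega(a)\gamma(a)^2}\,\mathcal C(a)
   \ll\frac{Q\log\log Q}{\sqrt{\log Q}} .
\]
\end{lemma}

\begin{proof}
\emph{Mean values.}
Let $Q^{1-\delta}\ll H\ll Q$, let $q_{g_1},q_{g_2}\le Q^\delta$, and let
$\theta$ be a twist whose modulus has norm $Q^{O(\delta)}$. Open
$\lambda_0$ and divide $m$ dyadically. All lengths are $O(M)$. If $\delta$
is small enough, Proposition \ref{prop:twisted} with $w=w_0$ gives
\begin{equation}\label{eq:level}
 \Delta_H\bigl(\theta(u)\,\mathcal C(g_1u)\overline{\mathcal C(g_2u)}\bigr)
    \ll HQ^{-\vartheta/(2n)} .
\end{equation}
Under $\EE$, the values $\chi_p(u)$ have the joint moments of independent
random variables, each zero with probability $1/q_p$ and otherwise uniform
on $\mu_n$. Write $b_1\sim b_2$ if $b_1/b_2$ is the $n$-th power of a
fractional ideal. We have $|c_b|\ll\lambda^+(b)q_b^{-1/2-1/\log Q}$. Since
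$n\ge3$, \eqref{eq:pointwise} and \eqref{eq:RS} give
\begin{equation}\label{eq:diagonal}
 \sum_{b_1\sim b_2}|c_{b_1}c_{b_2}|\ll
 \prod_p\Bigl(1+\frac{|\lambda(p)|^2}{q_p^{1+2/\log Q}}+O(q_p^{-9/8})\Bigr)\ll\log Q .
\end{equation}
So the mean of $|\mathcal C(gu)|^2$ is $O(\log Q)$, even after conditioning
on which primes divide $u$.

\emph{Conductors with no factor in $\mathscr P$.}
Take Selberg's weight $\varsigma(u)=(\sum_{d\mid u}y_d)^2$ for $\mathscr P$.
Here $y_1=1$, $|y_d|\le1$, and $d$ runs over squarefree products of primes
in $\mathscr P$ with $q_d\le Q^\delta$. The optimal choice gives
\[
 \EE\varsigma=\Bigl(\sum_d\prod_{p\mid d}\frac1{q_p-1}\Bigr)^{-1}
   \ll\frac{\log\log Q}{\log Q}.
\]
As $1_{d\mid u}=\prod_{p\mid d}(1-\chi_{p^n}(u))$, the weight is a
combination of $Q^{O(\delta)}$ twists allowed in \eqref{eq:level}, with
bounded coefficients. For small $\delta$, \eqref{eq:level} and
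\eqref{eq:diagonal} give
$\sum_{q_u\ll Q}\varsigma(u)|\mathcal C(u)|^2\ll Q\log Q\cdot\EE\varsigma$.
Also $\sum_{q_u\ll Q}\varsigma(u)\ll Q\,\EE\varsigma$. By Cauchy--Schwarz,
these conductors contribute $O(Q\sqrt{\log Q}\,\EE\varsigma)$, which is the
stated bound.

\emph{The remaining conductors.}
If $a$ is squarefree and has a factor in $\mathscr P$, Ramar\'e's identity
reads
\[
 1=\sum_{a=pu,\ p\in\mathscr P}\bigl(1+\#\{p'\in\mathscr P:p'\mid u\}\bigr)^{-1}.
\]
By \eqref{eq:gauss},
$\gamma(pu)^2=\gamma(p)^2\gamma(u)^2\rr(u,p)^2\chi_p(u)^4$. The right side
vanishes when $p\mid u$, so no coprimality condition is needed. Divide the
primes into $O(\log Q)$ blocks, each with $P<q_p\le2P$ and $[p]$ fixed,
where $P_1\le P\le Q^\delta$. In a block we have $q_u\le H$ with
$H\asymp Q/P$. Separate $W(q_{pu}/Q)$ by Mellin inversion. The block is
then $O(\sup_x\sum_{q_u\le H}|\Psi(u)|)$, where
\[
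 \Psi(u)=\sum_px_p\bar\chi_p(u)^4\,\mathcal C(pu),\qquad|x_p|\le1 .
\]
By Cauchy--Schwarz and \eqref{eq:level}, this is
$O(H(\EE|\Psi|^2)^{1/2}+Q^{1-\vartheta/(4n)})$. The blocks thus contribute
$O(Q/\log Q)$ in total, once we prove
\begin{equation}\label{eq:typeII}
 \EE|\Psi|^2\ll P^2(\log Q)^{-4}.
\end{equation}

\emph{Proof of \eqref{eq:typeII} for $n\ne4$.}
Open the square. A term with $p_1=p_2$ is $O(\log Q)$. A term with
$p_1\ne p_2$ is at most the sum of $|c_{b_1}c_{b_2}|$ over
$b_1p_2^4\sim b_2p_1^4$. Since $n\nmid4$, each $p_i$ must divide $b_1b_2$.
In the Euler product of \eqref{eq:diagonal}, the factors at $p_1$ and $p_2$
are therefore replaced by $O(P^{-3/8})$. Hence
$\EE|\Psi|^2\ll P^{5/4}\log Q$, which suffices.

\emph{Proof of \eqref{eq:typeII} for $n=4$.}
Now $\bar\chi_p(u)^4=1-1_{p\mid u}$. By \eqref{eq:diagonal} and Minkowski's
inequality, the terms with $1_{p\mid u}$ have root mean square
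$O(\sqrt{P\log Q})$. The rest of $\Psi$ is $\sum_bc_bX_b\chi_b(u)$, where
$X_b=\sum_px_p\chi_b(p)$. Write $b=b_0k^4$ with $b_0$ fourth-power-free.
For fixed $k$, distinct $b_0$ are orthogonal. The root mean square is thus
at most
\begin{equation}\label{eq:quartic}
 \sum_k\Bigl(\sum_{b_0}|c_{b_0k^4}X_{b_0k^4}|^2\Bigr)^{1/2}.
\end{equation}
We claim that, uniformly in $k$,
\[
 \sum_{q_{b_0}\le B}|X_{b_0k^4}|^2\ll BP^2\min(B,P)^{-1/9}.
\]
If $B\ge P^3$, Lemma \ref{lem:crude} with the primes as columns gives
$O(BP)$. If $B<P^3$, the ninth power of the prime sum has bounded
coefficients and length $(2P)^9\ge B^3$. The transposed inequality gives
$\sum|X_{b_0k^4}|^{18}\ll P^{18}$, and H\"older's inequality proves the
claim.

Combine the claim with $|X_b|\ll P$, Cauchy--Schwarz and \eqref{eq:RS}. For
$B\ll Q$ this gives
\[
 \sum_{q_{b_0}\asymp B}\frac{\varrho(b_0)^2}{q_{b_0}}|X_{b_0k^4}|^2
   \ll(\log Q)^{O(1)}P^2\min(B,P)^{-1/18}.
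\]
On the support of $c_b$ we have $\min(B,P)\gg P_1/q_k^4$. So
\eqref{eq:quartic} is
\[
 \ll(\log Q)^{O(1)}PP_1^{-1/36}\sum_kq_k^{-3/2+1/9}.
\]
The exponent of $\log Q$ does not depend on $C_1$. Taking $C_1$ large
proves \eqref{eq:typeII}.
\end{proof}

\subsection{Short columns in the quartic case}

\begin{lemma}\label{lem:quartic}
If $n=4$, then
$\sum^\flat_a\overline{\omega(a)\gamma(a)^2}(\mathcal B(a)-\mathcal C(a))\ll Q/\log Q$.
\end{lemma}

\begin{proof}
At $p\mid a$, the restriction of $\chi_a^*$ to the local units is the
quartic residue symbol or its conjugate, the choice being the same for all
$a$ and $p$. The square of its Gauss sum is the quadratic Gauss sum times a
Jacobi sum $J_p$. Hence
\[
 \gamma(a)^2=\gamma\bigl((\chi_a^*)^2\bigr)\prod_{p\mid a}q_p^{-1/2}J_p .
\]
A quadratic Hecke character has global root number one, so the first factor
depends only on $[a]$. By Weil's theorem \cite{We} for $\mathbb Q(i)$ and
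the Hasse--Davenport lifting relation, there is a fixed unitary Hecke
character $\Xi$ of $K$ with $\Xi(p)=-q_p^{-1/2}J_p$. Thus $\gamma(a)^2$ is a
constant multiple of $\mu(a)\Xi(a)$ on the class $\sigma$.

The polynomial $\mathcal B-\mathcal C$ has $O(P_1)$ bounded coefficients,
supported on $q_b\le P_1$. After expanding the class condition, it suffices
to know that
\[
 \sum_a\mu(a)\overline{\omega\Xi(a)}\,\nu(a)\chi_b(a)W(q_a/Q)\ll_AQ(\log Q)^{-A}
\]
for $q_b\le(\log Q)^{C_1}$. This is the Siegel--Walfisz theorem for the
M\"obius function twisted by Hecke characters. It follows from the classical
zero-free region \cite[Theorem 5.35]{IK} and Siegel's theorem over $K$;
see \cite{Mi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first} and Corollary \ref{cor:nonvanishing}]
Lemmas \ref{lem:truncate}--\ref{lem:quartic} give \eqref{eq:goal}, and hence
the theorem. The factors $L(\frac12,\pi_p\otimes\eta_p)$ are finite and
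nonzero. For a nonzero $W\ge0$ supported in $(\frac12,1)$, the first moment
therefore has absolute value $\gg Q$. On $\mathscr F$ we have
$\hgt(\chi)\ll q(\chi)$. Cauchy--Schwarz and \eqref{eq:second} show that
$\gg Q^{1-\eps}$ terms are nonzero. Each of these characters has order
exactly $n$ on the units at any prime dividing $a$, so its order is $n$.
\end{proof}

\section*{AI use disclosure}

This paper was produced by an AI system. It has not been refereed.

\end{document}
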